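\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\noindent\textbf{Proof:}}{\hfill$\Box$\medbreak}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{H^n_{\C}}
\newcommand{\PP}{P^n_{\C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\im}{\mathrm{Im}\,}

\title[Branched uniformization]{Branched uniformization of closed spherical CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed spherical CR manifold of dimension at least five, and every embeddable one of dimension three, has a finite cover that bounds a branched complex hyperbolic manifold. The structure is a uniformization unless there is essential branching along a compact divisor. We deduce that, in dimension at least five, every deformation of a uniformization is a uniformization, and that for a large class of fundamental groups, including free groups and hyperbolic surface groups, all spherical CR structures come from convex cocompact groups. Finally, we show that no closed real hyperbolic manifold of dimension at least five carries a spherical CR structure.
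\end{abstract}

\maketitle

\section{Introduction}

A geometric structure says most about a manifold when the manifold can be recovered from the holonomy group. For Riemannian geometries on closed manifolds this is always possible. For the geometries that live at infinity of negatively curved symmetric spaces it is not, since the holonomy need not be discrete and the developing map need not be a covering.

We consider spherical CR structures, which are modeled on the sphere $\partial_\infty\HH=S^{2n-1}$ with the action of $G=PU(n,1)$, $n\geq 2$. Such a structure on a connected manifold $M$ has a developing map $\dev:\widetilde M\to S^{2n-1}$ and a holonomy representation $\rho:\pi_1(M)\to G$, whose image we denote by $\Gamma$. It is a \emph{uniformization} if $\dev$ induces an injective map on $\widetilde M/\ker\rho$. In that case $\Gamma$ is discrete, and $M$ is the quotient of an open subset of the sphere. The basic problems are to decide which structures are uniformizations, to decide which manifolds carry one, and to describe their deformations.

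In dimension three these problems have been studied mostly through examples. Many circle bundles are uniformizable~\cite{gkl},~\cite{agg}. Schwartz found uniformizations of cusped and of closed real hyperbolic manifolds~\cite{rhochi},~\cite{richBook}, and further ones appear in~\cite{derauxfalbel},~\cite{parkerwill},~\cite{acosta} and~\cite{maxie}. By analyzing a Ford domain, Deraux~\cite{deraux} proved that the uniformization of the figure eight knot complement survives small deformations that keep the peripheral holonomy parabolic.

General results have required an additional hypothesis, such as amenable holonomy~\cite{goldmantorus},~\cite{miner}, a circle action~\cite{kt}, or positive Webster curvature~\cite{ccy}. The result closest to ours is due to Nemirovski and Shafikov~\cite{ns}, after work of Burns and Shnider~\cite{bs} and of Huang and Ji~\cite{hj}. It says that a strictly pseudoconvex domain with spherical boundary in a Stein \emph{manifold} is covered by the ball. Now a closed spherical CR manifold of dimension at least five always bounds a Stein \emph{space}. That space can be singular, however, and then the structure can fail to be a uniformization, see section~\ref{sec:examples}.

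Our main result identifies the only way in which this can fail. Roughly speaking, a \emph{branched filling} of $M$ is a compact complex manifold bounded by $M$, with a complex hyperbolic structure that is allowed to branch along one compact divisor and to have cusps along another. The branching is \emph{essential} if somewhere it has the form $(z_1,\dots,z_n)\mapsto(z_1^k,z_2,\dots,z_n)$ with $k\geq2$. Definition~\ref{dfn:filling} makes this precise.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected spherical CR manifold of dimension $2n-1$. If $n=2$, assume that $M$ has a CR embedding in some $\C^N$.
\begin{enumerate}
\item The cover of $M$ corresponding to some finite index subgroup of $\Gamma$ has a branched filling.
\item The structure on $M$ is a uniformization if and only if that filling has no essential branching. In that case $M=\Gamma\backslash\Omega_\Gamma$, where $\Omega_\Gamma$ is the whole domain of discontinuity.
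\end{enumerate}
\end{thm}

Thus in dimension at least five there is no assumption on the curvature, the holonomy or the topology. In dimension three embeddability cannot be dropped, see Remark~\ref{rmk:nonemb}.

The first consequence is that, for closed manifolds in higher dimension, stability of the kind found in~\cite{deraux} always holds, and holds globally.

\begin{thm}\label{thm:deform}
Let $M$ be a closed connected manifold of dimension at least five. Then the uniformizations form an open and closed subset of the space of spherical CR structures on $M$.
\end{thm}

Note that $\rho$ may have a kernel, so part of the statement is that nearby representations of $\pi_1(M)$ satisfy all the relations of $\Gamma$.

For many fundamental groups there is no room for branching, and we get a classification.

\begin{thm}\label{thm:classify}
Let $n\geq3$, and let $\Pi$ be a word hyperbolic group with $H^{2n-2}(\Pi;\R)=0$. Then every closed spherical CR manifold of dimension $2n-1$ with fundamental group $\Pi$ has injective developing map, and its holonomy is faithful and convex cocompact.

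If $\Pi$ is torsion-free, this gives a bijection between isomorphism classes of such manifolds and conjugacy classes of convex cocompact subgroups of $PU(n,1)$ isomorphic to $\Pi$.
\end{thm}

\begin{cor}\label{cor:diffeo}
Let $M$ be a closed connected spherical CR manifold of dimension $2n-1\geq5$. If $\pi_1(M)$ is free of rank $r$, then $M$ is diffeomorphic to the connected sum of $r$ copies of $S^1\times S^{2n-2}$. If $\pi_1(M)$ is the fundamental group of a closed hyperbolic surface, then $M$ is diffeomorphic to a linear sphere bundle over that surface.
\end{cor}

Finally, Schwartz's closed hyperbolic examples have no analogue in higher dimension.

\begin{thm}\label{thm:volume}
Every closed spherical CR manifold of dimension at least five has simplicial volume zero. In particular, it has no Riemannian metric of negative sectional curvature.
\end{thm}

This last result is softer than the others, since it uses only the topology of the Stein filling. For related restrictions on fillable manifolds, see~\cite{pp} and~\cite{bcs}.

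To prove Theorem~\ref{thm:main}, we first extend the structure to the regular part of the Stein filling. This step is in the spirit of~\cite{bs} and~\cite{ns}. An argument of Kashiwara~\cite{kashiwara} then controls the monodromy around the exceptional divisors of a resolution, which leads to part~(1). Part~(2) is an instance of the principle that discreteness is decided in complex codimension one, familiar from~\cite{dm} and~\cite{thurston}. In those papers the deeper strata have explicit conical models. We have no such models, and we replace them by an integral estimate which shows that almost every disk in $\HH$ can be lifted to the filling.

We do not determine which divisors occur as branch loci. We also do not treat non-compact manifolds, and the question of which hyperbolic 3-manifolds are uniformizable is not settled here.

\section{The branched Fuchsian examples}\label{sec:examples}

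The following examples go back to~\cite{bs}. They are not used in the proofs, but they show that branching has to be allowed.

Let $\Lambda\subset SU(n-1,1)$ be a torsion-free cocompact lattice, acting on $\HH$ with an invariant hyperplane. Then $\Lambda\backslash\HH$ is a disk bundle in a line bundle $L$ over $\Lambda\backslash H^{n-1}_\C$. Suppose that $L=L_1^{\otimes k}$ with $k\geq2$. This can be arranged by passing to a finite cover if $n=2$, and also if $\Lambda$ is arithmetic of the simplest type, by~\cite{st}. The $k$-th power map $L_1\to L$ gives a disk bundle in $L_1$ a complex hyperbolic structure, branched along the zero section. Its boundary $M_k$ is a spherical CR manifold, and $\widetilde M_k/\ker\rho$ covers $S^{2n-1}\setminus S^{2n-3}$ with degree $k$.

The manifold $M_k$ still covers a uniformizable one, but the CR connected sum of two copies of $M_k$ does not. Indeed, since $k\geq 2$, each copy develops onto the complement of a $(2n-3)$-sphere even after a small ball is removed. The two spheres are disjoint, so the developing map of the connected sum is surjective, while its holonomy group is infinite.

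\section{Basic complex hyperbolic geometry}\label{sec:basic}

General references for this section are~\cite{goldman} and~\cite{kapovich}. We think of $\HH$ as a ball in $\PP$.

\subsection{The Siegel domain}\label{sec:siegel}

Sending a boundary point to infinity identifies $\HH$ with
$$
\{(w,f)\in\C\times\C^{n-1}\ :\ h>0\},\qquad h=\im w-|f|^2.
$$
We normalize the K\"ahler form to be
\begin{equation}\label{eq:omega}
\omega=-i\partial\bar\partial\log h=\frac{i}{h}\sum_j df_j\wedge d\bar f_j+\frac{i}{h^2}\,\partial h\wedge\bar\partial h.
\end{equation}
The Heisenberg group consists of the translations
\begin{equation}\label{eq:heis}
(w,f)\mapsto\bigl(w+\tau+2i\langle f,a\rangle+i|a|^2,\ f+a\bigr),\qquad (a,\tau)\in\C^{n-1}\times\R.
\end{equation}
We call $g\in G$ unipotent if $\Ad(g)$ is unipotent. A nontrivial unipotent element has a unique fixed point in the closed ball, and it has the form~\eqref{eq:heis} when that point is sent to infinity. It commutes with no loxodromic element. A subgroup of $G$ without loxodromic elements either fixes a point of $\HH$, or preserves the function $h$ in suitable Siegel coordinates.

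A subgroup of $G$ is \emph{neat} if, for each of its elements $g$, the eigenvalues of $\Ad(g)$ generate a torsion-free group. Neat groups are torsion-free, and every finitely generated subgroup of $G$ has a neat subgroup of finite index~\cite[Theorem~6.11]{raghunathan}.

\subsection{Collars and Stein fillings}

From now on $M$ is a closed connected spherical CR manifold. If a finite cover $M'$ of $M$ is a uniformization, then so is $M$, and the converse holds when $\pi_1(M')$ contains $\ker\rho$. For a uniformization, $\Gamma$ acts properly on the image of $\dev$, so $M$ is a compact component of $\Gamma\backslash\Omega_\Gamma$.

Since $G$ acts on $\PP$, the manifold $M$ is a real hypersurface in a complex manifold $U\simeq M\times(-1,1)$ modeled on $(G,\PP)$. One side of $M$ is modeled on $\HH$, and we call it the \emph{inner collar}. It has infinite volume, and $M$ is at infinite distance from its points.

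After shrinking $U$, there is a connected normal Stein space $V^+$ in which $U$ is the complement of a compact set, and in which $M$ bounds a relatively compact domain $V$ containing the inner collar. For $n\geq3$ this is Rossi's theorem~\cite{rossi}. For $n=2$ it holds when $M$ is embeddable, by the theorem of Harvey and Lawson~\cite{hl} followed by normalization. \emph{We assume throughout that $M$ is embeddable if $n=2$.} The space $V$ has finitely many singular points, and we denote its regular part by $V^*$.

\subsection{Branched fillings}

Branched structures are understood as in~\cite{bd}, so charts are only required to be generically invertible.

\begin{dfn}\label{dfn:filling}
A branched filling of $M$ consists of a compact connected complex manifold with boundary $Y\cup M$, a compact simple normal crossing divisor $B=F+R$ in $Y$, and an atlas of holomorphic maps from open subsets of $Y\setminus F$ to $\HH$ that differ locally by elements of $G$, with the following properties.
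\begin{enumerate}
\item Near $M$, the atlas is that of the inner collar.
\item The charts are local biholomorphisms precisely on $Y\setminus B$.
\item Near each point of $F$, in coordinates where $F=\{z_1\cdots z_k=0\}$, the charts are given in suitable Siegel coordinates by
\begin{equation}\label{eq:cusp}
w=w_0(z)+\sum_{l=1}^k\frac{\tau_l}{2\pi i}\log z_l,\qquad f=f(z),
\end{equation}
where $\tau_l>0$, and $w_0$ and $f$ are holomorphic across $F$.
\end{enumerate}
A component of $R$ is essential if the restriction of the charts to it has generic rank $n-1$. The filling has essential branching if $R$ has an essential component.
\end{dfn}

Near a general point of an essential component, the charts map the component isomorphically onto a smooth hypersurface. Hence they read $(z_1^k,z_2,\dots,z_n)$ in suitable coordinates, and $k\geq2$ because the Jacobian vanishes. Inessential components arise, for instance, by blowing up a point in an unbranched manifold. Formula~\eqref{eq:cusp} with $k=1$ describes the toroidal compactification of an ordinary cusp.

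\section{Extension to the Stein filling}\label{sec:extension}

\begin{lem}\label{lem:morse}
There is a proper strictly plurisubharmonic function $\phi:V^*\cup M\to(-\infty,0]$ with $\phi^{-1}(0)=M$. The map $\pi_1(M)\to\pi_1(V^*\cup M)=\pi_1(V^*)$ is onto, and it is an isomorphism if $n\geq3$.
\end{lem}

\begin{pf}
Choose holomorphic functions $g_i$ on $V^+$ whose common zeros in $\overline V$ are the singular points, and holomorphic functions $x_j$ that embed a neighborhood of $\overline V$. Then $\phi_0=\log\sum|g_i|^2+\sum|x_j|^2$ is strictly plurisubharmonic on $V^*\cup M$, and tends to $-\infty$ at the singular points. After subtracting a constant, $\phi_0<-1$ on $\overline V$.

Let $\varrho$ be a strictly plurisubharmonic defining function for $M$, negative on the inner collar. On a small collar $\{-\epsilon\leq\varrho\leq0\}$, replace $\phi_0$ by a regularized maximum of $\phi_0$ and $c\varrho$, with $c$ large. This gives $\phi$, which we may perturb to a Morse function. Its critical points have index at most $n$. Using $-\phi$, we see that $V^*\cup M$ is obtained from $M$, up to homotopy, by attaching cells of dimension at least $n$.
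\end{pf}

\begin{prop}\label{prop:extend}
The complex hyperbolic structure of the inner collar extends to $V^*$, with holonomy group $\Gamma$.
\end{prop}

\begin{pf}
We first extend the projective structure. Recall that the Schwarzian derivatives of a local biholomorphism $y=y(x)$ are
$$
S^k_{ij}=A^k_{ij}-\frac{1}{n+1}\sum_l\bigl(\delta^k_iA^l_{lj}+\delta^k_jA^l_{li}\bigr),\qquad
A^k_{ij}=\sum_m\frac{\partial x_k}{\partial y_m}\frac{\partial^2y_m}{\partial x_i\partial x_j}.
$$
They determine $y$ precisely up to projective transformations. Moreover, holomorphic functions $S^k_{ij}$ arise locally in this way if and only if they satisfy a certain system of polynomial differential equations, see~\cite{gunning}.

Let $p\in V^*$. Choose holomorphic functions $x_1,\dots,x_n$ on $V^+$ that are coordinates at $p$. Choose also a holomorphic function $g$ with $g(p)\neq0$, which vanishes at the singular points of $V^+$ and at the critical points of $x$. The Schwarzian derivatives of the projective charts with respect to $x$ are single-valued meromorphic functions on $U$, with poles in $\{g=0\}$. For large $N$ the functions $g^NS^k_{ij}$ are holomorphic near $M$. By the Hartogs theorem for normal Stein spaces of dimension at least two~\cite{mp}, they extend to $V$.

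The set $V^*\cap\{g\neq0\}$ is connected and meets $U$. Hence the extended functions $S^k_{ij}$ satisfy the same differential equations, and they define a projective structure on that set. The intersection of two such sets is also connected and meets $U$, so the corresponding structures agree on it. We get a projective structure on $V^*$, whose holonomy group is $\Gamma$ by Lemma~\ref{lem:morse}.

Since $\Gamma\subset G$, the set $Z\subset V^*$ of points that develop outside $\HH$ is well defined. It is closed, and disjoint from the inner collar. Every point of $\PP\setminus\HH$ lies on a projective line disjoint from $\HH$, so every point of $Z$ lies on a small holomorphic disk contained in $Z$. If $Z$ were non-empty, $\phi$ would attain a maximum on it, which is impossible for a strictly plurisubharmonic function.
\end{pf}

\section{The structure near the singular points}\label{sec:singular}

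Let $Y\to V$ be a resolution that is projective over each singular point and an isomorphism over $V^*$, and whose exceptional set $E$ is a simple normal crossing divisor. We identify $V^*$ with $Y\setminus E$. A \emph{meridian} is a small positively oriented loop around a component of $E$.

\subsection{Monodromy of the meridians}

The first part of the following lemma is due to Kashiwara~\cite{kashiwara}. We give a proof, which yields the second part as well.

\begin{lem}\label{lem:meridian}
Let $r:\pi_1(V^*)\to\Pi$ be a homomorphism, and let $\mu$ be a meridian.
\begin{enumerate}
\item If $\Pi=GL(N,\C)$, the eigenvalues of $r(\mu)$ are roots of unity.
\item If $\Pi$ is word hyperbolic, $r(\mu)$ has finite order.
\end{enumerate}
\end{lem}

\begin{pf}
Cut a neighborhood of $E$ by $n-2$ general hyperplanes. This gives a smooth surface that meets every component of $E$ and is transverse to all its strata. It intersects $E$ in a normal crossing curve $\bigcup C_i$, and the meridians $\mu_i$ of the $C_i$ are meridians of $E$. This curve is contracted by the map to $V$, so the matrix $(C_i\cdot C_j)$ is negative definite~\cite{mumford}.

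Let $H_i$ be the fundamental group of the normal circle bundle of $C_i$, restricted to the complement of the other curves. The element $\mu_i$ is central in $H_i$. For each $j\neq i$ and $p\in C_i\cap C_j$, the group $H_i$ contains a meridian $\mu_{j,p}$ of $C_j$, and in the abelianization of $H_i$ we have
\begin{equation}\label{eq:plumbing}
-(C_i\cdot C_i)\,\mu_i=\sum_{j,p}\mu_{j,p}.
\end{equation}

Suppose we have numbers $m_i\geq0$ with the following property: whenever $m_i>0$, there is a homomorphism $\ell_i:H_i\to\R$ with $\ell_i(\mu_i)=m_i$ and $\ell_i(\mu_{j,p})\leq m_j$ for all $j,p$. Then~\eqref{eq:plumbing} gives $C_i\cdot\sum m_jC_j\geq0$ whenever $m_i>0$. Hence $(\sum m_jC_j)^2\geq0$, and all the $m_i$ vanish.

For~(1), let $\ell:\C^*\to\R$ be any homomorphism of abstract groups. Let $m_i$ be the maximum of $|\ell(\zeta)|$ over the eigenvalues $\zeta$ of $r(\mu_i)$. The generalized eigenspace $W$ of a maximizing eigenvalue is invariant under $H_i$, and we can take
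$$
\ell_i(\gamma)=\pm\,\ell\bigl(\det r(\gamma)|_W\bigr)/\dim W.
$$
So the eigenvalues are killed by every $\ell$, which means that they are roots of unity.

For~(2), let $m_i$ be the stable word length of $r(\mu_i)$. It is positive if and only if $r(\mu_i)$ has infinite order. In that case the centralizer of $r(\mu_i)$ is virtually cyclic with infinite center, so the stable length on it is the absolute value of a homomorphism to $\R$. This provides $\ell_i$.
\end{pf}

\subsection{Construction of the branched filling}

Let $\Gamma'\subset\Gamma$ be a neat subgroup of finite index. By Proposition~\ref{prop:extend}, the corresponding cover $M'$ of $M$ extends to a cover of $V^*$. By the Grauert--Remmert extension theorem for finite covers, it extends further to a normal space that is finite over $V^+$, hence Stein. So $M'$ has a Stein filling, also when $n=2$. We replace $M$ by $M'$, which changes neither the property of being a uniformization nor the set $\Omega_\Gamma$. Part~(1) of Theorem~\ref{thm:main} then follows from the next statement.

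\begin{prop}\label{prop:filling}
If $\Gamma$ is neat, the structure on $V^*$ extends to a branched filling with underlying manifold $Y$, and $B\subset E$. The divisor $F$ consists of the components whose meridian has nontrivial holonomy.
\end{prop}

This is a simple case of the nilpotent orbit theorem~\cite{schmid}, and it has a direct proof.

\medbreak
\begin{pf}
Take a polydisk in which $E=\{z_1\cdots z_m=0\}$. The holonomies $T_1,\dots,T_m$ of the meridians commute. They are unipotent, by neatness and by Lemma~\ref{lem:meridian} applied to the adjoint representation.

If they are all trivial, the developing map is single-valued and bounded in the ball model. So it extends across $E$, with values in the open ball by the maximum principle.

Otherwise the $T_l$ have a common fixed point on the sphere, and they take the form~\eqref{eq:heis} with parameters $(a_l,\tau_l)$. Fix all variables but $z_l$, and write $z_l=e^{2\pi i\zeta}$. Then $w$ maps a half plane to the upper half plane. By the Schwarz lemma,
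$$
|f|^2<|w|\leq C\,\im\zeta
$$
when $0\leq\mathrm{Re}\,\zeta\leq1$ and $\im\zeta$ is large. The function $f-a_l\zeta$ is single-valued in $z_l$ and has logarithmic growth, so it extends to $z_l=0$. Since $|f|=O(\sqrt{\im\zeta})$, we must have $a_l=0$. In the same way $w-\tau_l\zeta$ extends, and $\tau_l\geq0$ because $\im w>0$.

Thus $f$ and $w-\sum\frac{\tau_l}{2\pi i}\log z_l$ are single-valued, and their Laurent series contain no negative powers. This is~\eqref{eq:cusp}, with $\tau_l>0$ exactly when $T_l\neq1$. Finally, the zero set of the Jacobian in $Y\setminus F$ is a hypersurface contained in $E$, and we take $R$ to be its closure.
\end{pf}

\section{The unbranched case}\label{sec:unbranched}

In this section $\Gamma$ is neat, and $Y$ is the filling of Proposition~\ref{prop:filling}. The manifold $X=Y\setminus B$ is complex hyperbolic, but it need not be complete. It contains $V^*$ as the complement of an analytic subset, so $\pi_1(M)\to\pi_1(X)$ is onto.

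\subsection{An integral estimate}

Choose a smooth function $\lambda:X\to[1,\infty)$, constant near $M$, such that $\lambda+\log|s|$ is smooth across $B$ for every reduced local equation $s$ of $B$. Set $\Psi=\log\lambda$, so that $\Psi$ tends to infinity along $B$. Gradients and integrals on $X$ refer to the complex hyperbolic metric. We write
$$
\Phi(t)=t^2\log^{3/2}(e+t).
$$

\begin{lem}\label{lem:estimate}
\begin{enumerate}
\item The complement in $X$ of any neighborhood of $M$ has finite volume.
\item The function $|\nabla\Psi|^2$ is integrable on $X$.
\item If there is no essential branching, $\Phi(|\nabla\Psi|)$ is integrable on $X$.
\end{enumerate}
\end{lem}

\begin{pf}
It is enough to work in a small polydisk centered at a point of $B$, where $B=\{z_1\cdots z_m=0\}$ and $F=\{z_1\cdots z_k=0\}$ with $0\leq k\leq m$. The charts have the form~\eqref{eq:cusp}, with an empty sum if $k=0$. We write $\lesssim$ and $\asymp$ for comparisons up to positive constants, and we set
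$$
y_a=-\log|z_a|,\qquad P=1+\sum_{l\leq k}|z_l|^{-2}.
$$
Then
$$
\lambda\asymp\sum_{a\leq m}y_a,\qquad h\asymp1+\sum_{l\leq k}y_l,\qquad h\lesssim\lambda.
$$
Note that $|z_a|^{-2}$ times Lebesgue measure in the variable $z_a$ is $dy_a\,d(\arg z_a)$.

Since $f$ is bounded and $h$ is bounded below, equation~\eqref{eq:omega} shows that the metric is comparable to the one for which $dw/h$ and the $df_j/\sqrt h$ are orthonormal. Let $\Theta=df_1\wedge\dots\wedge df_{n-1}$, and let $\Theta_j$ be the same product with $df_j$ omitted. For an $(n,0)$-form, let $|\cdot|$ denote the modulus of its coefficient in the coordinates $z$, and let $\vol$ denote the density of the volume in these coordinates. For every $(1,0)$-form $\alpha$, we get
\begin{equation}\label{eq:norms}
\vol\asymp h^{-n-1}|dw\wedge\Theta|^2,\qquad
\|\alpha\|^2\,\vol\asymp h^{1-n}|\alpha\wedge\Theta|^2+h^{-n}\sum_j|\alpha\wedge dw\wedge\Theta_j|^2.
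\end{equation}
In particular $\vol\lesssim h^{-n-1}P$, which proves~(1).

The form $\lambda\,\partial\Psi$ is a combination, with bounded coefficients, of the forms $dz_j$ and $dz_a/z_a$ with $a\leq m$. By~\eqref{eq:cusp} and~\eqref{eq:norms},
\begin{align}
\|dz_j\|^2\,\vol&\lesssim h^{1-n}P,\label{eq:smooth}\\
\|dz_a/z_a\|^2\,\vol&\lesssim|z_a|^{-2}\Bigl(h^{1-n}+h^{-n}\sum_{l\leq k,\ l\neq a}|z_l|^{-2}\Bigr).\label{eq:log}
\end{align}
Part~(2) follows, because $\lambda^{-2}\lesssim y_a^{-2}$ and $h^{-n}\lesssim y_l^{-2}$.

Now assume that there is no essential branching, and let $\alpha=dz_a/z_a$ with $k<a\leq m$. The map $(w,f)$ has rank at most $n-2$ on $\{z_a=0\}$. So the forms $\alpha\wedge\Theta$ and $\alpha\wedge dw\wedge\Theta_j$ have zero residue along that hypersurface, and their coefficients are holomorphic in $z_a$. By the maximum principle in the variable $z_a$, the form $\alpha$ satisfies the better bound~\eqref{eq:smooth}. Therefore
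\begin{equation}\label{eq:better}
|\nabla\Psi|^2\,\vol\lesssim\lambda^{-2}\Bigl(h^{1-n}P+h^{-n}\sum_{l<l'\leq k}|z_lz_{l'}|^{-2}\Bigr).
\end{equation}
The coefficient of $dw\wedge\Theta$ is meromorphic, with zeros and poles only on $B$, so it is a Laurent monomial in $z_1,\dots,z_m$ times a unit. Together with~\eqref{eq:norms} and~\eqref{eq:better}, this gives $\log(e+|\nabla\Psi|)\lesssim\lambda$. Since $\lambda^{-1/2}\lesssim h^{-1/2}$, we obtain
$$
\Phi(|\nabla\Psi|)\,\vol\lesssim h^{\frac12-n}P+h^{-\frac12-n}\sum_{l<l'\leq k}|z_lz_{l'}|^{-2}.
$$
As $n\geq2$, part~(3) follows from the convergence of $\int_1^\infty y^{-3/2}dy$ and of $\int_1^\infty\!\int_1^\infty(y+y')^{-5/2}dy\,dy'$.
\end{pf}

\subsection{Lifting paths and disks}

Fix $o\in\HH$, and let $\G$ be the space of germs at $o$ of holomorphic local isometries $\HH\to X$. This is the unitary frame bundle of $X$. Composition with a chart identifies $\G$ locally with $G$, up to left translation. So $\G$ carries a Haar measure, which projects to a multiple of the volume of $X$. We regard $\Psi$ and $|\nabla\Psi|$ as functions on $\G$.

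Let $Q$ be either $[0,1]$ or the closed unit disk, and let $g:Q\to G$ be smooth with $g(0)=1$. We say that $\sigma\in\G$ \emph{continues over} $Q$ if there is a continuous map $Q\to\G$ that sends $0$ to $\sigma$ and is locally a left translate of $g$. Such a map is unique. The same terminology applies to star-shaped subsets of $Q$.

\begin{lem}\label{lem:lift}
If $Q=[0,1]$, almost every $\sigma\in\G$ continues over $Q$. If there is no essential branching, the same holds when $Q$ is the disk.
\end{lem}

\begin{pf}
We treat the disk first. For $q\in Q$, let $\G_q$ be the open set of germs that continue over the segment $[0,q]$, and let $T_q\sigma$ be the value of the continuation at $q$. The map $T_q:\G_q\to\G$ is injective, since a continuation can be run backwards. It is locally right multiplication by $g(q)$, so it preserves the measure, $G$ being unimodular. By Lemma~\ref{lem:estimate},
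$$
\int_\G\int_{\{q\,:\,\sigma\in\G_q\}}\Phi\bigl(|\nabla\Psi|(T_q\sigma)\bigr)\,dq\,d\sigma\leq\mathrm{area}(Q)\int_\G\Phi(|\nabla\Psi|)<\infty.
$$
So the inner integral is finite for almost every $\sigma$. Fix such a $\sigma$, and let $\Delta\subset Q$ be the largest open disk centered at $0$ over which it continues. The projection of $q\mapsto T_q\sigma$ to $X$ has the same Lipschitz bound as $q\mapsto g(q)o$. Hence $u(q)=\Psi(T_q\sigma)$ satisfies $\int_\Delta\Phi(|\nabla u|)<\infty$.

We claim that $u$ is bounded. If $\bar u$ is its mean value, then for all $a\in\Delta$
$$
|u(a)-\bar u|\leq C\int_\Delta\frac{|\nabla u(q)|}{|q-a|}\,dq,
$$
see~\cite[Lemma~7.16]{gt}. For all $s,t\geq0$, we have
$$
st\leq\Phi(s)+Ct^2\log^{-3/2}(e+t),
$$
as one sees by distinguishing whether or not $t\leq s\log^{3/2}(e+s)$. Take $s=|\nabla u(q)|$ and $t=1/|q-a|$. The integral of the last term is bounded independently of $a$, which proves the claim.

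The image of $\Delta$ in $X$ therefore stays away from $B$. It has finite diameter, so it also stays away from $M$, and it is relatively compact in $X$. Over a compact subset of $X$, all germs extend to a ball of fixed radius. So $\sigma$ continues over a neighborhood of $\overline\Delta$ in $Q$, and $\overline\Delta=Q$ by maximality.

For the interval, the same argument with part~(2) of Lemma~\ref{lem:estimate} gives $\int|u'|^2<\infty$, and again $u$ is bounded.
\end{pf}

\begin{cor}\label{cor:degree}
If $\Gamma$ is discrete, the number of preimages under the local isometry $X\to\Gamma\backslash\HH$ is almost everywhere constant (possibly infinite).
\end{cor}

\begin{pf}
Let $\nu(x)$ be the number of preimages of $x$ under the induced map $\G\to\Gamma\backslash G$. Given $g\in G$, continuation along a path from $1$ to $g$ injects the fiber over $x$ into the fiber over $xg$, for almost every $x$. By Fubini's theorem, for almost every $x$ we have $\nu(x)\leq\nu(xg)$ for almost every $g$. So $\nu$ is almost everywhere equal to its essential infimum.
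\end{pf}

\subsection{Injectivity of the developing map}

The following completes the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:criterion}
The following conditions are equivalent.
\begin{enumerate}
\item There is no essential branching.
\item The developing map $D:\widetilde X\to\HH$ is injective.
\item The structure on $M$ is a uniformization.
\end{enumerate}
When they hold, $\pi_1(X)=\Gamma$ and $M=\Gamma\backslash\Omega_\Gamma$. Moreover, $\Gamma\backslash(\HH\cup\Omega_\Gamma)$ is then the union of a compact set and finitely many cusps, each of which is the quotient of a horoball by a lattice in the Heisenberg group.
\end{prop}

For $n\geq3$, the description of the quotient in the last two sentences is Burns' theorem, see~\cite{nr} and~\cite{kapovich}.

\medbreak
\begin{pf}
Assume~(1), and suppose that $D(x)=D(x')$. We may take this point to be $o$. Join $x$ to $x'$ by a smooth path $\beta$ that is constant near its ends. The loop $D\circ\beta$ is the boundary of a smooth map $c$ from the unit disk $Q$ to $\HH$, which we can take equal to $o$ on the radius $[0,1]$. Using a smooth section of $G\to\HH$, write $c(q)=g(q)o$ with $g=1$ on that radius.

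Let $\sigma\in\G$ be given by the local inverse of $D$ at $x$. By Lemma~\ref{lem:lift}, there are germs $\sigma_j\to\sigma$ that continue over $Q$. The resulting disks lift to $\widetilde X$, with centers tending to $x$. Their boundaries are closed loops, and they converge to $\beta$, because continuation along a path depends continuously on the initial germ. Hence $x=x'$, which proves~(2).

Assume~(2). Then the holonomy is faithful on $\pi_1(X)$, so the boundary of the universal cover of $X\cup M$ is $\widetilde M/\ker\rho$. The developing map is a local homeomorphism from this universal cover to the closed ball. It is injective on the interior, hence injective. This proves~(3).

Assume~(3). The map $X\cup M\to\Gamma\backslash(\HH\cup\Omega_\Gamma)$ is a local homeomorphism that is injective on $M$, so it is injective on a small collar of $M$. That collar has infinite volume, and the rest of $X$ has finite volume. So the constant in Corollary~\ref{cor:degree} is $1$. An essential component would produce an open set of points with at least two preimages, and~(1) follows.

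The last paragraph also shows that the complement of the collar in $\Gamma\backslash\HH$ has finite volume. So $\Gamma\backslash\Omega_\Gamma$ has no component other than $M$. By the thick-thin decomposition, the remaining ends are finitely many cusps with compact cross-sections. The rotational parts of their fundamental groups are finite, hence trivial by neatness.
\end{pf}

\section{Topology of spherical CR manifolds}\label{sec:topology}

\subsection{Groups that exclude branching}

The form $\omega$ defines a class in the continuous cohomology of $G$. For a group $\Pi$ mapping to $G$, we denote its pullback by $\kappa\in H^2(\Pi;\R)$.

\begin{prop}\label{prop:kappa}
Let $\Pi$ be the holonomy group of $M$ or, if $n\geq3$, either the holonomy group or the fundamental group. Suppose that $\Pi$ is word hyperbolic, and that $\kappa^{n-1}=0$ in $H^{2n-2}(\Pi;\R)$. Then the structure is a uniformization, and $\Gamma$ is convex cocompact. If $n\geq3$, then $\rho$ is faithful.
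\end{prop}

\begin{pf}
We may pass to the cover of $M$ given by a neat finite index subgroup of $\Gamma$, since this preserves the hypotheses and does not change $\ker\rho$. By section~\ref{sec:extension}, the holonomy of $V^*$ factors through a homomorphism $r:\pi_1(V^*)\to\Pi$. By Lemma~\ref{lem:meridian}, there is an $N$ such that $r(\mu)^N=1$ for all meridians $\mu$. In particular, $F$ is empty.

Give $Y$ the orbifold structure $\mathcal Y$ with multiplicity $N$ along each component of $E$. Then $r$ factors through the fundamental group of $\mathcal Y$, so it induces a ring homomorphism
$$
H^*(\Pi;\R)\to H^*(\mathcal Y;\R)=H^*(Y;\R).
$$
The image of $\kappa$ is represented by the smooth semipositive form $\omega_Y$ obtained by pulling back $\omega$ by the charts. Hence $\omega_Y^{n-1}$ has integral zero over each component of $E$, and the charts have rank less than $n-1$ on each component. This means that $R=E$ and $X=V^*$, and that there is no essential branching.

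By Proposition~\ref{prop:criterion}, the structure is a uniformization and $\pi_1(V^*)=\Gamma$. If $n\geq3$, Lemma~\ref{lem:morse} shows that $\rho$ is faithful. In all cases $\Gamma\simeq\Pi$ contains no copy of $\Z^2$. So there are no cusps, and $\Gamma\backslash(\HH\cup\Omega_\Gamma)$ is compact.
\end{pf}

This proves the first part of Theorem~\ref{thm:classify}, and shows that $M=\Gamma\backslash\Omega_\Gamma$ is determined by $\Gamma$. Conversely, let $\Pi$ be torsion-free, and let $\Gamma\simeq\Pi$ be convex cocompact. It is not a cocompact lattice, since $\kappa^{n-1}=0$. Let $\Omega_0$ be a component of $\Omega_\Gamma$, with stabilizer $\Gamma_0$. Theorem~\ref{thm:main}, applied to the closed manifold $\Gamma_0\backslash\Omega_0$, gives $\Omega_0=\Omega_{\Gamma_0}\supset\Omega_\Gamma$. So $\Gamma\backslash\Omega_\Gamma$ is connected, with holonomy group $\Gamma$, and by Proposition~\ref{prop:kappa} its fundamental group is $\Gamma$. This proves the second part.

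\begin{rmk}\label{rmk:nonemb}
Let $\Gamma\subset SO_0(2,1)\subset PU(2,1)$ be a torsion-free cocompact Fuchsian group. Its manifold at infinity is the unit tangent bundle of a surface, and $\kappa=0$. A fiberwise double cover has the same holonomy group, but it is not a uniformization. By Proposition~\ref{prop:kappa} it is not embeddable, so it has no branched filling. The same applies to its covers given by finite index subgroups of $\Gamma$. So the hypothesis for $n=2$ in Theorem~\ref{thm:main} is needed.
\end{rmk}

\subsection{Free groups and surface groups}

We now prove Corollary~\ref{cor:diffeo}. By Theorem~\ref{thm:classify}, $M$ is the boundary of the compact oriented aspherical manifold $W=\Gamma\backslash(\HH\cup\Omega_\Gamma)$, and $\pi_1(M)=\pi_1(W)$. Since $\dim W\geq6$, there is an embedded graph or surface $K$ in the interior of $W$ whose inclusion is a homotopy equivalence. Let $N$ be a regular neighborhood of $K$. It is a $1$-handlebody, or a linear disk bundle over the surface.

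Let $C$ be the closure of $W\setminus N$. Since $K$ has codimension at least three, the inclusions of $\partial N$ and of $M$ in $C$ induce isomorphisms on fundamental groups. Excision in the universal cover shows that the first is a homotopy equivalence, and Poincar\'e duality gives the same for the second. Free groups and surface groups have trivial Whitehead group~\cite{waldhausen}. By the $s$-cobordism theorem, $M$ is diffeomorphic to $\partial N$.

\subsection{Simplicial volume}

We now prove Theorem~\ref{thm:volume}, for which we may assume $M$ connected. If $E$ is empty, the set $L$ below is empty as well.

Take the real oriented blow-up of $Y\cup M$ along each component of $E$, which amounts to using polar coordinates in the variables that define $E$. This gives a compact oriented topological manifold with interior $V^*$ and boundary $M\sqcup L$. By Lemma~\ref{lem:morse}, the classifying map $M\to K(\pi_1(M),1)$ extends over it. So the fundamental classes of $M$ and $L$ have the same image, up to sign. By Gromov's mapping theorem~\cite{gromov}, the classifying map of $M$ preserves the $\ell^1$-seminorm, hence $\|M\|\leq\|L\|$.

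There is a natural map $L\to E$, and each point of $E$ has a neighborhood whose preimage is homotopy equivalent to a torus. Since $E$ has covering dimension $2n-2$, the manifold $L$ has an open cover by amenable sets, of multiplicity at most $2n-1=\dim L$. By Gromov's vanishing theorem, such a cover forces $\|L\|=0$. Closed negatively curved manifolds have positive simplicial volume~\cite{gromov}, which gives the last assertion.

\section{Stability of uniformizations}\label{sec:stability}

We conclude with the proof of Theorem~\ref{thm:deform}. Structures are topologized by smooth convergence of developing maps on compact sets. We use the Ehresmann--Thurston principle~\cite{ceg}: for a compact manifold, possibly with boundary, every representation close to the holonomy is the holonomy of a nearby structure, and on a closed manifold two nearby structures with the same holonomy are isotopic.

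\subsection{Limits of uniformizations}

Let $(\dev_j,\rho_j)$ be uniformizations converging to $(\dev,\rho)$, and suppose that $\dev(x)=\dev(x')$. There are points $x_j\to x$ with $\dev_j(x_j)=\dev_j(x')$, so $x'=\gamma_jx_j$ for some $\gamma_j\in\ker\rho_j$. Since $\pi_1(M)$ acts freely and properly on $\widetilde M$, the sequence $\gamma_j$ is eventually equal to a fixed $\gamma$. Then $x'=\gamma x$ and $\rho(\gamma)=1$, so the limit is a uniformization.

\subsection{Stability of the relations}

Now let $M$ be a uniformization, with $n\geq3$. It is enough to show that nearby structures are uniformizations on some finite cover, so we assume that $\Gamma$ is neat.

\begin{prop}\label{prop:relations}
Every representation $\rho':\pi_1(M)\to G$ close enough to $\rho$ is trivial on $\ker\rho$.
\end{prop}

\begin{pf}
We have $\pi_1(M)=\pi_1(V^*)$ and $\Gamma=\pi_1(X)$. So $\ker\rho$ is normally generated by the meridians of the components of $E$ that are not in $B$. Let $E_0$ be one of these finitely many components, and let $E_0^*$ be the complement in $E_0$ of the other components of $E$. The meridian $\mu$ of $E_0$ is central in the fundamental group $H$ of the normal circle bundle of $E_0^*$.

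We claim that $\rho(H)$ contains a loxodromic element. Otherwise it preserves either the function $|z|^2$ in a suitable ball model, or the function $-h$ in a suitable Siegel model. Both functions are plurisubharmonic and bounded above, and neither is constant on a nonconstant holomorphic disk. The invariant function pulls back to $E_0^*$ and extends plurisubharmonically to the compact manifold $E_0$, so it is constant there. This is impossible, because the charts restrict to immersions on $E_0^*$.

The space of representations is locally path connected. By Lemma~\ref{lem:meridian}, the eigenvalues of $\Ad\,\rho'(\mu)$ are roots of unity for every $\rho'$, so they are constant along paths. Hence $\rho'(\mu)$ is unipotent when $\rho'$ is close to $\rho$. Being loxodromic is an open condition, so $\rho'(\mu)$ also commutes with a loxodromic element, and it is trivial.
\end{pf}

\subsection{Stability of the filling}

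Remove the cusps from $\Gamma\backslash(\HH\cup\Omega_\Gamma)$, and enlarge the result slightly across $M$. This gives a compact manifold with boundary, modeled on $(G,\PP)$, whose fundamental group is $\Gamma$. Consider a structure on $M$ close to the given one, with holonomy $\rho'$. By Proposition~\ref{prop:relations}, $\rho'$ is also the holonomy of a nearby structure on this compact manifold. The points that develop into the sphere form a hypersurface close to $M$, which is isomorphic to the deformed CR manifold. The region inside that hypersurface is modeled on $\HH$.

It remains to restore the cusps. Let $\Lambda\subset\Gamma$ be a cusp group, and let $z\neq1$ be a commutator in $\Lambda$. Since $z$ is central, $\Lambda$ preserves each generalized eigenspace of $\Ad\,\rho'(z)$, and $z$ acts on it with determinant $1$. So the eigenvalues are roots of unity of bounded order, and $\rho'(z)$ is a nontrivial unipotent element when $\rho'$ is close to $\rho$. The group $\rho'(\Lambda)$ fixes its fixed point $p$, which is close to the original one. It contains no loxodromic element, so it acts isometrically on a horosphere centered at $p$.

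The cross-section of the cusp remains transverse to the geodesics ending at $p$. Projection along these geodesics models it on the horosphere. This is a Riemannian structure on a closed manifold, hence complete. So the universal cover of the cross-section develops onto a graph over the horosphere, and we can attach the quotient by $\rho'(\Lambda)$ of the region between that graph and $p$.

We obtain a complete complex hyperbolic manifold with fundamental group $\Gamma$, whose boundary at infinity is the deformed CR manifold. Its developing map is injective on the universal cover, hence also on the boundary $\widetilde M/\ker\rho$ of that cover. The deformed structure is therefore a uniformization, and Theorem~\ref{thm:deform} is proved.

\end{document}
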